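# Persistent laminations for non-fibered knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a non-fibered hyperbolic knot in $S^3$ with a minimal genus Seifert surface whose complement is a handlebody. We use the surface to build an essential lamination in the complement of $K$ which extends to a taut foliation in every non-trivial Dehn surgery. Such knots therefore have strong Property P and satisfy the cabling conjecture. They include all non-fibered small knots.

## §0 Introduction

An essential lamination in a knot complement is *persistent* if it remains essential after every non-trivial Dehn surgery. The surgered manifolds are then irreducible and covered by $\mathbb R^3$ [GO]. Brittenham [Br] calls this *strong Property P*; it implies the cabling conjecture for the knot.

The L-space conjecture has since sharpened the question of which knots have such laminations. A knot is *persistently foliar* if every non-meridional slope is the boundary slope of a co-oriented taut foliation of its exterior. Delman and Roberts [DR] conjecture that this holds unless the knot has an L-space surgery or a reducible surgery. Non-fibered knots have no L-space surgeries [Gh], [Ni], so every non-fibered hyperbolic knot should be persistently foliar.

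For arbitrary knots, Gabai [Ga] and Li and Roberts [LR] realize the slopes near $0$. Persistent examples have come from a special local piece of the knot or its Seifert surface [Br], [DR], from special diagrams [Sa], [Ly], and from computation [Du]. Our hypothesis is only that a Seifert surface be *free*, meaning that its complement is a handlebody.

**Theorem.** *Let $K\subset S^3$ be a non-fibered hyperbolic knot with a free Seifert surface of minimal genus. Then its exterior contains a transversely oriented essential lamination $\Lambda$ which, for every non-meridional slope $r$, extends to a co-oriented taut foliation meeting the boundary transversely in a linear foliation of slope $r$. In particular, $\Lambda$ is persistent and $K$ is persistently foliar.*

**Corollary.** *Such a knot has strong Property P and satisfies the cabling conjecture. Every non-trivial surgery on it carries a co-oriented taut foliation, as the L-space conjecture predicts.*

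The proof first uses the Seifert surface to order the lifts of the knot to the universal cover of its exterior (§§2–3). It then turns the ordering into an essential lamination (§§4–5).

The first half uses Juhász's sutured Floer polytope [J1], [J2], and ideas on orders and trees from [BG] and [ADS]. Orderings with a convex peripheral subgroup are studied by Boyer and Clay [BC]. That an ordering gives a possibly inessential lamination is known [Du], [BHW], and Li [Li] obtained taut foliations from orderings in Heegaard genus two. Our cost function is a version of Scharlemann's generalized Thurston norm [Sc], and the exchange arguments follow Floyd and Oertel [FO].

## §1 The motivating example

Throughout, $M$ is the exterior of $K$, $G=\pi_1(M)$, and $P=\langle\mu,\lambda\rangle$ is the peripheral subgroup. We write $X=G/P$ for the set of cusps of $\widetilde M$.

The simplest lamination of [Br] is transversely oriented, and the knot lies in a complementary region with two meridional spikes. Transverse arcs then compare some pairs of points of $X$. We reverse this, starting from a $G$-invariant linear order on $X$.

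Such an order gives a lamination at once. In an ideal tetrahedron with vertices $a<b<c<d$, place normal disks separating $a$, then $\{a,b\}$, then $\{a,b,c\}$ from the other vertices. The resulting branched surface carries a lamination, but its leaves usually compress. It does minimize $-\chi+\varepsilon w$ for large $\varepsilon$, where $w$ counts intersections with edges. We will lower $\varepsilon$ towards zero and modify the lamination so that it stays minimal.

The knot $5_2$ shows where the order comes from. The complement of its Seifert surface is a product outside a solid torus, whose sutures wind twice around it. Four lifts of the surface meet each lift of this solid torus, and its core rotates them by a half turn. They have no invariant linear order, but they do have an invariant cyclic order. That is what we generalize.

## §2 Ordering the sheets

A *sutured handlebody* is a taut, balanced sutured manifold $(N,\gamma)$ with $N$ a handlebody. Its positive and negative *sheets* are the components of the preimages of $R_+$ and $R_-$ in $\widetilde N$. A *gap* in a cyclically ordered set is a linear order inducing the cyclic order.

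**Proposition 2.1.** *The sheets of a sutured handlebody have a $\pi_1(N)$-invariant cyclic order.*

We need a way to amalgamate cyclic orders.

**Lemma 2.2.** *Let a group act on an oriented tree. Suppose we are given, equivariantly, cyclically ordered sets $X_v$ and $X_e\neq\emptyset$, order-preserving injections of $X_e$ into the sets at its two ends, and an injection of the edges at $v$ into $X_v$. Then the union of the $X_v$, glued along the $X_e$, has an invariant cyclic order extending the given ones.*

*Proof.* Let $X_v^n$ be the union of the $X_u$ with $u$ within distance $n$ of $v$. We order these sets inductively, so that for adjacent $v,v'$ the orders agree on $B=X_v^n\cap X_{v'}^n$.

A point of $X_{v'}^n\setminus B$ determines a gap in $B$. To order $X_v^{n+1}$, insert this point in the first gap of $X_v^n$ inducing that gap if the edge $vv'$ leaves $v$, and in the last one if the edge enters $v$. Points from the same edge which land in the same gap keep their order. Points from different edges are ordered as those edges are, in the linear order given by the gap.

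Now $X_v^{n+1}\cap X_{v'}^{n+1}=X_v^n\cup X_{v'}^n$. Both ends order this set in the same way: within each gap of $B$, the points from the terminal vertex come first. Take the union over $n$. ∎

**The gluing construction.** Let $(N,\gamma)\rightsquigarrow(N',\gamma')$ be a taut decomposition along a surface $D$ without closed components. Then $D$ is incompressible, and the components of $N'$ are sutured handlebodies. Assume Proposition 2.1 for them.

The lifts of $D$ cut $\widetilde N$ into pieces $N_v$, indexed by the vertices of an oriented tree. A lift $e$ lies in a positive sheet of the piece below it and in a negative sheet of the piece above it. Each sheet of $N_v$ is divided, in the pattern of a tree, into lifts of $D$, which we call *doors*, and pieces of $\widetilde R_\pm$, which we call *tiles*. Let $\partial^\pm e$ be the set of components of $e\cap\widetilde R_\pm$. An element of $\partial^+e$ determines a positive tile on each side of $e$. The positive sheets of $\widetilde N$ are obtained by joining these tiles.

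The doors in a sheet have an invariant linear order. Indeed, by [ADS], $\Gamma/\Delta$ has an invariant order if every subgroup $J\ne\Delta$, generated by $\Delta$ and finitely many further elements, has a non-zero homomorphism to $\mathbb Z$ killing $\Delta$. For an incompressible subsurface of a compact orientable surface with boundary, this holds by inspecting a compact core of the $J$-cover.

We now construct equivariant total preorders $\preceq$ on the tiles of each positive sheet. Begin with $\preceq^0$, in which all tiles are tied.

Given $\preceq^k$, preorder $\partial^+e$ using its tiles in the piece *above* $e$. Compare first their sheets, in the cyclic order opened at the sheet containing $e$, and then use $\preceq^k$. Call the result $\le^{k+1}$.

To define $\preceq^{k+1}$, use $\preceq^k$ first. If two tiles are still tied, follow the path between them in their sheet. Compare them at the greatest door $e$ on this path whose entrance and exit in $\partial^+e$ are not tied by $\le^{k+1}$. This is a lexicographic comparison, so it is a total preorder.

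By induction, $\le^{k+1}$ refines $\le^k$, and $\preceq^k$ agrees with $\le^k$ on the tiles adjoining a door. In the limit, the two sides of $e$ induce the same preorder on $\partial^+e$, and the ties satisfy:

$(*)$ Elements of $\partial^+e$ are tied exactly when their tiles above $e$ lie in one sheet and are tied. Tiles in one sheet are tied exactly when each door between them is entered and left through tied elements.

Treat the negative tiles symmetrically. Let $X_v$ consist of the tiles of $N_v$ modulo ties, together with its doors. Order it first by sheets, and within a sheet put the tiles before the doors. Let $X_e$ be $\partial^+e\cup\partial^-e$ modulo ties, or $\{e\}$ if that set is empty. From either side, $\partial^+e$ and $\partial^-e$ are complementary intervals of $X_e$, with the same linear orders.

Lemma 2.2 now gives an equivariant map from the sheets of $\widetilde N$ to a cyclically ordered set. By $(*)$, it is injective provided that tied elements of $\partial^\pm e$ always lie in one sheet of $\widetilde N$. This is automatic if $D$ is horizontal or consists of product annuli, since then $|\partial^\pm e|\le1$.

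**Lemma 2.3.** *If $N$ is horizontally prime and $N'$ is not a product, then tied elements lie in one sheet of $\widetilde N$.*

*Proof.* We treat positive elements. Call a path in $D$, with ends on $R_+$, *tied* if its lifts join tied elements. Regard $D$ as part of $R'_-$. By $(*)$, a tied path $\alpha$ is homotopic in $N'$, rel endpoints, to a path $\alpha'\subset R'_+$ all of whose passages through $D$ are tied.

Suppose tied paths $\alpha,\beta$ in a door have linked ends. We claim all four ends are tied by $\le^k$, for every $k$. The loops $\alpha\cup\alpha'$ and $\beta\cup\beta'$ lie on the boundary of a simply connected 3-manifold, so they cross an even number of times. Hence $\alpha'$ and $\beta'$ lie in one sheet, and either share a tile or link in a door. The claim follows by induction on $k$.

Take a maximal family of disjoint, non-parallel, embedded tied arcs. By the claim, any tied path can be surgered along these arcs, and then along itself, into tied paths with fewer crossings. So every tied path is homotopic into a subsurface $D_0$, namely a neighborhood of $D\cap R_+$ and the arcs, with complementary disks filled in. We leave one disk unfilled in any component which would otherwise have no free boundary. Then $D_0$ collapses to the union of $D\cap R_+$ and some of the arcs, $\alpha_1,\dots,\alpha_m$.

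The loop theorem and the usual cut and paste give disjoint product disks $E_i\subset N'$ with bottoms $\alpha_i$. Their tops are homotopic into $R_+\cup D_0$, so they can be isotoped there. Put
$$Y=R_+\cup D_0\cup E_1\cup\dots\cup E_m .$$
Then $\chi(Y)=\chi(R_+)$, so the frontier of a neighborhood of $Y$ also has this Euler characteristic.

No component of the frontier is a sphere. A sphere would give a 2-cycle in the preimage of $Y$ in $\widetilde N$. The bottom of a lowest lift of an $E_i$ in that cycle could not cancel.

Since $N$ is taut, the closed components of the frontier are therefore tori, and the rest is a horizontal surface. If it is parallel to $R_+$, then each $\alpha_i$ is homotopic into $R_+$, and we are done.

Suppose it is parallel to $R_-$. Each torus bounds a solid torus or lies in a ball, so the preimage of $Y$ is connected. All positive sheets of $\widetilde N$ then have the same image under our map.

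It follows that each $N_v$ has only one positive sheet. Two sheets containing tiles would give different images. So suppose one of two positive sheets is a door $e$ with $\partial^+e=\emptyset$. Every door has positive tiles somewhere above it, since $\widetilde N$ lies within bounded distance of $\widetilde R_+$. Thus there are positive tiles on both sides of $e$, and these too have different images.

Hence, in each component of $N'$, the surface $R'_+$ is connected and carries the fundamental group. So $N'$ is a product, a contradiction. ∎

*Proof of Proposition 2.1.* We use the following results of Juhász [J1], [J2], which apply because $H_2(N)=0$.

1. The rank of $SFH(N,\gamma)$ is at least $1$, with equality only for products. It is multiplicative under disjoint union and horizontal decomposition.
2. $N$ can be decomposed along incompressible product annuli into reduced pieces, without changing the rank.
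3. If $N$ is reduced and horizontally prime, its polytope has dimension $b_1(N)$. Every proper face comes from a taut decomposition whose $SFH$ is the part supported on that face.

Induct on the rank. By (2) and the gluing construction, we may assume that $N$ is reduced. If $N$ is not horizontally prime, a horizontal surface splits it into pieces of smaller rank, and the construction applies again.

Otherwise, suppose $b_1(N)\ge2$, and decompose along an edge of the polytope. The result has smaller rank and is not a product, so Lemma 2.3 finishes the step. Finally, a ball has only two sheets, and the sheets of a solid torus are cyclically ordered around $\partial D^2\times\mathbb R$. ∎

## §3 Ordering the cusps

From now on $K$ is as in the Theorem, and $F$ is its free minimal genus Seifert surface.

**Proposition 3.1.** *$G$ acts on $\mathbb R$, preserving orientation, with an orbit $X\cong G/P$ unbounded in both directions. Every point stabilizer is free or abelian, and no non-trivial element fixes an interval pointwise.*

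*Proof.* Let $T$ be the tree dual to the lifts of $F$. Its vertex stabilizers are free. The edges at a vertex are the sheets of the complement of $F$, so Proposition 2.1 orders them cyclically. This makes $T$ a planar tree, and gives its set of ends $\mathcal E$ an invariant cyclic order.

*Stabilizers of ends are abelian.* Since $F$ is not a fiber, $\pi_1(F)$ is geometrically finite, by work of Thurston and Bonahon [Bo]. The convex hulls of the limit sets of its conjugates are therefore locally finite in $\mathbb H^3$. So a loxodromic element fixes only finitely many edges of $T$.

The stabilizer of an end maps to $\mathbb Z$ by translation towards that end. Each element of the kernel fixes a ray, so is parabolic or trivial. If the kernel is trivial, the stabilizer is cyclic or trivial. Otherwise the stabilizer fixes a cusp. In particular, the forward end $\omega$ of the axis of $\mu$ has stabilizer exactly $P$.

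*Stabilizers of gaps in $\mathcal E$ are free or abelian.* Given a gap, orient each edge of $T$ towards the half-tree whose ends contain an initial segment of the gap's linear order. At most one edge leaves each vertex. So the orientation singles out a vertex or an end, and the stabilizer fixes it.

Now unroll $\mathcal E$ to a linearly ordered set $\widetilde{\mathcal E}$ with deck group $\mathbb Z$. Since $H^2(G;\mathbb Z)=0$, the action lifts. The group $\pi_1(F)$ fixes an edge of $T$, hence a gap, and it permutes the lifts of that gap by deck translations. As $\lambda$ lies in its commutator subgroup, $\lambda$ fixes those lifts. Therefore $\lambda$ fixes each lift $\tilde\omega$ of $\omega$. After twisting the lifted action by a homomorphism $G\to\mathbb Z$, so does $\mu$.

Thus $X=G\tilde\omega$ is a linearly ordered copy of $G/P$. Complete it, and fill each jump with an interval, to obtain $\mathbb R$. The stabilizer of a point of $\mathbb R$ fixes a Dedekind cut of $X$, hence a gap in $\mathcal E$. An element fixing an interval fixes two cusps, and so is trivial. ∎

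## §4 Building the lamination

Fix an ideal triangulation of $M$ with $n$ tetrahedra and a strict angle structure; one exists by [HRS]. Lift it to $\widetilde M$, so that its vertices are the points of $X$. Distances are measured in the dual graph.

For $\varepsilon>0$, the *cost* of a surface is $-\chi+\varepsilon w$, where the *weight* $w$ counts its points on edges. A piece $\delta$ of the surface in a tetrahedron contributes
$$-\chi(\delta)+\sum_{\text{corners}}\Big(\frac{\pi-\theta}{2\pi}+\frac{\varepsilon}{d}\Big),$$
where $\theta$ is the angle and $d$ the valence of the edge.

The angle conditions have three standard consequences [La]. Normal disks have positive cost. A surface meeting the faces only in normal arcs has no sphere components. Normal tori are vertex links.

We also need an isoperimetric bound:

**(I)** *The weight of a disk in a normal surface is bounded in terms of the length of its boundary.*

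Indeed, the formula with $\varepsilon=0$ bounds the number of quadrilaterals. The triangles then form a region of bounded perimeter immersed in the cusp planes, so their number is bounded too.

### States

Disjoint normal disks cut a tetrahedron into *blocks*. All but at most six are products between parallel disks. The others, including those containing the vertices, are *core* blocks.

Label the blocks by *levels* in an ordered $G$-set $\Omega\supset X$, so that adjacent blocks have different levels and the block at a vertex $x$ has level $x$. A product block is *monotone* if its level lies between those of its neighbors, and *turning* otherwise. Monotone blocks may be inserted or deleted freely. A *state* is an equivariant labelling of all tetrahedra, with finitely many blocks in each, such that the two labellings of each face agree up to monotone pieces.

For $t\in\Omega$, insert a monotone block of level $t$ wherever possible. The blocks of level $t$ then form the *layer* $C_t$. Its boundary consists of two normal surfaces: the *top*, facing higher levels, and the *bottom*.

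A *cut* of $C_t$ is a $G_t$-invariant surface without sphere components which divides $C_t$ into an upper and a lower part. We require it to be a single normal disk in each block outside a cocompact set. The top and bottom, pushed inside, are cuts. If $t\in X$, the cusp may lie on either side of a cut. Differences of cost and weight between cuts are measured in $C_t/G_t$.

A state is *stable* if, in every layer, both top and bottom have least cost among all cuts. Cuts of least cost are *tight*. We will also keep track of the following property.

**(L)** *In each layer, no tight cut is heavier than the bottom, except possibly one with the cusp below it.*

In a stable state no top or bottom has a compact component in $\widetilde M$. Otherwise an innermost one would give a compact component of a layer with only a top or only a bottom, and discarding it would lower the cost. So a sphere in a layer bounds a ball in that layer. Whenever an operation creates a sphere, we discard it along with anything inside it.

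**Lemma 4.1.** *There is a constant $m$, independent of $\varepsilon$, with the following property. Any cut can be changed, without increasing $-\chi$ or $w$ and without passing a cusp, into a normal cut such that each $I$-bundle formed by product blocks between two of its own disks has at most $m$ blocks modulo $G_t$ and meets a core block.*

We call such a cut *reduced*.

*Proof.* Normalize the cut $Z$ as usual, by compressions and by pushing across returning arcs. The normal top and bottom are barriers.

Let $J$ be one of the $I$-bundles, trimmed away from the core blocks. There are at most $6n$ orbits of core blocks, so the boundary of $\partial_hJ$ has bounded length. Suppose $Z\setminus\partial_hJ$ has $q$ disk components, and add them to $\partial_hJ$. If some component becomes a disk, then (I) bounds the size of $J$.

Otherwise $\chi(\partial_hJ)+q\le0$. Replacing $\partial_hJ$ by $\partial_vJ$ then creates at most $q/2$ spheres, so after discarding them $-\chi$ has not increased. The weight drops if $J$ is large or meets no core block. Repeat. ∎

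A tight cut thus has no returning arcs, and it normalizes to a reduced cut without moving its points on the edges. In a stable state, the number of turning blocks is bounded modulo $G$. Each lies within distance $m$ of a core block of its layer. Farther from the core blocks, a reduced cut is a single disk in each block.

Fix $\rho=4m+4$. Two core blocks are *linked* if they have the same level and lie within distance $\rho$. The classes generated by this relation are *clusters*. A state is *rooted* if it has only one orbit of clusters, which is then the orbit containing the cusps.

### Three moves

**Lemma 4.2 (Shifting).** *In a stable state, reassign the levels of the core blocks equivariantly, keeping those of the vertices. Suppose every comparison $(<,=,>)$ between core blocks within distance $\rho$ is unchanged. Then the result is a stable state, and* (L) *is preserved.*

*Proof.* Each turning block follows the nearby core block of its layer, and the labels still match across faces. The part of each layer within distance $m+1$ of its core blocks is unchanged. This part contains any compact component having only a top or only a bottom. It also determines the costs and weights of the reduced cuts, cluster by cluster. ∎

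Given $t$ and a homomorphism $\alpha:G_t\to\mathbb Z$, we *refine* $\Omega$ by replacing $t$ with a copy of $\mathbb Z$ on which $G_t$ acts through $\alpha$, and doing the same along the orbit of $t$. *Merging* is the reverse operation. With $\alpha=0$, it includes identifying two adjacent levels.

**Lemma 4.3 (Merging).** *Merging preserves stability. For stable states it preserves* (L).

*Proof.* Let $C$ be the merged layer and $\Gamma$ its stabilizer. Let $L_k$ be the bottom of the layer labelled $k\in\mathbb Z$, and put $L=\bigcup L_k$.

Choose a compact part $C'$ of $C/\Gamma$ containing everything within distance $\rho$ of the core blocks, with no adjoining complementary piece compact. All our surfaces are single parallel disks in the blocks outside $C'$. Hence their spheres, and their disks with boundary in $C'$, lie in $C'$.

Let $Z$ be a least cost cut of $C$. To prove (L), take it to be heaviest among those with the cusp, if there is one, above it. Put $Z$ and $L$ in normal form, meeting the faces in straight chords and meeting each other only in arcs in the tetrahedra. Subject to all this, minimize the number of crossings of chords in $C'$.

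The oriented double curve sum of $Z$ and $L$ is a union of surfaces $Z_k$, one in each layer $k$. Each $Z_k$ is a cut, apart from possible spheres. Summing block by block gives
$$\operatorname{cost}(Z)-\operatorname{cost}(\text{bottom})=\sum_{k\bmod\alpha(\Gamma)}\big(\operatorname{cost}(Z_k)-\operatorname{cost}(L_k)\big).\tag{1}$$
The same identity holds for weights. The closures of the components of $Z\setminus L$ and $L\setminus Z$ are *patches*.

*Step 1: no circle of $Z\cap L$ in $C'$ bounds a disk of negative cost in either surface.* If one does, choose such a disk $D$ of least weight; we may take it to be a patch.

Suppose $D\subset Z$, and compress along $D$ the boundary of the layer containing it. This lowers the cost, so by stability it splits off a sphere. Discarding the sphere cannot leave the cost lower, so $\partial D$ bounds a disk in $L$ of no greater weight. We may therefore assume that $D\subset L$.

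Now compress $Z$ along $D$. Again a sphere splits off, and by the choice of $D$ its other half is at least as heavy. The result has the same cost and weight as $Z$. After straightening it has fewer crossings, a contradiction.

Every sphere in a $Z_k$ therefore has non-negative cost. So each term in (1) is non-negative, and the bottom has least cost. By symmetry so does the top. This proves stability.

For (L), all terms in (1) now vanish. The spheres have cost zero, and the rest of each $Z_k$ is tight. Once we show that there are no spheres, the weight version of (1) gives (L).

*Step 2: no circle of $Z\cap L$ in $C'$ bounds a disk of cost zero in $L$.* Otherwise compress $Z$ along an innermost such disk. If no sphere splits off, we get a heavier tight cut. If one does, we reduce the number of crossings as before.

So a sphere consists of disk patches of $Z$ of cost zero, together with annular patches of weight zero. Let $D$ be such a disk patch. Compress along $D$ the boundary of its layer. By Steps 1 and 2 and stability, no sphere splits off. The result is tight, and has no returning arc. Consequently:

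$(**)$ If a segment of $D$ in a face runs from an edge $e$ to a chord of $L$, that chord does not end on $e$.

*Step 3: there are no spheres.* Two crossing chords always end on a common edge, and cut off a triangle with it. Call the crossing *regular* if they meet that edge with the same transverse orientation.

Suppose some crossing is irregular, and take an innermost irregular triangle, on an edge $e$. Every chord entering it ends on $e$ and crosses a side regularly. Two entering chords cannot cross each other inside the triangle, since that crossing would be irregular. So the region at the apex reaches $e$, and its chord sides are all oriented inwards or all outwards.

The boundary of this region is then a returning arc of some $Z_k$, and it must lie on a sphere. Its endpoints have positive weight, so they lie in disk patches of $Z$. This contradicts $(**)$.

So all crossings are regular. We can remove them one at a time, by sliding endpoints past each other across an empty triangle, without changing the arcs of the double curve sum. Those arcs are therefore normal, and there are no spheres. ∎

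**Lemma 4.4 (Splitting).** *Take a stable state, a level $t\notin X$, and a homomorphism $\alpha:G_t\to\mathbb Z$. There is a stable state, with levels in the refinement, which merges to the given one. It can be chosen to satisfy* (L) *if the given state does.*

*Proof.* Write $C=C_t$ and $\Gamma=G_t$, and assume $\alpha\ne0$. A *stack* is an increasing family of disjoint sphere-free surfaces $L_k$, $k\in\mathbb Z$, each separating the top of $C$ from its bottom, such that:

- $gL_k=L_{k+\alpha(g)}$ for $g\in\Gamma$;
- in each block, $L_k$ is parallel to the top for $k\gg0$ and to the bottom for $k\ll0$;
- outside a cocompact set $U$, each $L_k$ is a single disk in each block.

Stacks exist: spin a surface dual to $\alpha$ along the top and bottom.

Choose one block from each $\Gamma$-orbit. Let $a_k$ be the cost of $L_k$ in these blocks, less that of the top if $k>0$ and of the bottom if $k\le0$. The cost of the stack is $\sum a_k$. Replacing an $L_k$, equivariantly, by a cut of an adjacent layer changes this sum by the difference of their costs. So a stack of least cost is a stable state.

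To see that one exists, consider stacks which meet the faces in arcs and the tetrahedra in disks, and whose transverse orientation reverses at most $\kappa$ times along the edges of $C/\Gamma$. The pattern of $L_k$ in the chosen blocks has bounded complexity. Since the surfaces are nested, it changes only a bounded number of times as $k$ increases.

Where the pattern is constant over a long range of $k$, its $\Gamma$-translates fit together. They form a cut of $C$, apart from spheres too large to have negative cost; a small sphere would already occur in $L_k$. Since $C$ is stable, $a_k\ge0$ for all but boundedly many $k$. The remaining $a_k$ are bounded. So the cost is bounded below in terms of $\kappa$ and $U$.

The moves of Lemma 4.1, applied innermost first, increase neither $\kappa$ nor $U$. They therefore terminate in a reduced stack. For reduced stacks, $\kappa$ and $U$ are bounded in advance. We use only rational $\varepsilon$, so the costs are discrete and the minimum is attained.

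If a minimal stack violates (L), replace an $L_k$ by a heavier tight cut of the layer above it. This keeps the stack minimal, moves $L_k$ upwards, and increases the total weight.

That total, normalized like $\sum a_k$, is bounded along the process. For large $k$, $L_k$ stays parallel to the top in the chosen blocks. For all but boundedly many $k\le0$, its pattern is that of a tight cut of $C$, which by (L) is no heavier than the bottom. So the process stops. ∎

### Moving a cluster

The next lemma is why we need free stabilizers. The *signs* of a pointed ordered $\Gamma$-set $(\Omega,y)$ on a subset $S\subset\Gamma$ are the comparisons of $sy$ with $y$, for $s\in S$.

**Lemma 4.5.** *Let $\Gamma$ be free or free abelian, and let $S\subset\Gamma\setminus\{1\}$ be finite. Suppose $\Gamma$ acts on $\mathbb R$ and no element of $S$ fixes $y$. Then $(\mathbb R,y)$ is joined to the one-point $\Gamma$-set by a finite chain of pointed ordered $\Gamma$-sets. Consecutive terms either have the same signs on $S$, or differ by a refinement at the base point.*

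*Proof.* If $\Gamma$ is abelian, one homomorphism to $\mathbb Z$ realizes the signs.

If $\Gamma$ is free, retract it to a finitely generated free factor containing $S$. The set $S$ survives in a torsion-free nilpotent quotient. A subnormal series of this quotient, with infinite cyclic factors, gives finitely many refinements after which no element of $S$ fixes the base point.

Realize the resulting signs, and the given ones, by smooth actions on $\mathbb R$ with base point $0$. Join these two actions by a generic smooth path, moving each generator independently.

Consider a finite connected based graph, immersed in the rose, with $V$ vertices and $E$ edges. Embedding it in the orbit graph of $0$ imposes $E$ equations on $V$ unknowns: the positions of the other vertices, and the path parameter. Edges with the same label start at distinct points, so these equations can be perturbed independently. By transversality, graphs with $E>V$ never occur, and each graph with $E=V$ occurs at isolated solutions.

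Hence the stabilizer of $0$ is always cyclic or trivial, and it meets $S$ at only finitely many parameters. On either side of such a parameter, the signs on $S$ are those of a refinement of that cyclic stabilizer by a homomorphism to $\mathbb Z$. ∎

**Proposition 4.6.** *Let a stable state have its levels in $\mathbb R$, where some orbits may have been replaced by finitely many adjacent copies. If it is not rooted, we can raise one orbit of clusters to obtain a stable state of the same kind with fewer orbits of clusters. Property* (L) *is preserved.*

*Proof.* Choose a cluster containing no vertex, and a tetrahedron $\Delta$ containing one of its core blocks. Call the blocks in its orbit *moving*, and the others *fixed*. At every stage the moving core blocks will form one orbit of clusters, with a cluster $Q$ passing through $\Delta$. The level $y$ of $Q$ will lie in an orbit of levels of its own.

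Modulo its stabilizer, $Q$ has at most $6n$ core blocks. So there are a finite set $S\subset G\setminus\{1\}$ and a finite set $B$ of fixed levels, the same for every stage, with these properties. The stabilizer of $Q$ is generated by elements of $S$. All comparisons within distance $\rho$ that involve moving blocks are determined by comparing $y$ with $Sy$ and with $B$. By Lemma 4.2 we may replace $y$ by any level with the same comparisons.

We may also merge or split at $y$. Merging keeps a single moving orbit of clusters. Splitting may produce several. In that case, two core blocks in different orbits lie within distance $\rho$ and have levels in one copy of $\mathbb Z$. Raise the lower orbit one unit at a time, each step being a shift followed by a merge, until it first becomes linked to another orbit. Repeating restores a single orbit. The tetrahedron $\Delta$ still contains a moving core block, whose level we take as the new base point.

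Thus we can follow any chain of Lemma 4.5, in either direction, by inserting its terms in place of a point $t\in\mathbb R$ and taking $\Gamma=G_t$.

Next, $y$ always lies below some element of $B$. The top and bottom of the moving layer have equal cost. In the difference, disks between two moving blocks cancel, leaving disks between a moving and a fixed block. These exist and have positive cost, so for some of them the fixed block is the higher one.

Each $t\in\mathbb R$ has a neighborhood on which the signs of $S\setminus G_t$ are constant and which contains no point of $B$ other than copies of $t$. By compactness there is a sequence
$$t_0<y_0<t_1<y_1<\dots<t_r$$
running from the initial level to $\max B$, with $y_i$ in the neighborhoods of both $t_i$ and $t_{i+1}$. By Proposition 3.1, we can choose the $y_i$ so that no element of $S$ fixes them.

Lemma 4.5 carries the moving orbit from just above $t_i$ to $y_i$, and then from $y_i$ to just below $t_{i+1}$. There we merge it, in turn, with each fixed level that is a copy of $t_{i+1}$. If it becomes linked to a fixed cluster, we stop. If not, we shift it past that level. We treat the copies of $t_0$ in the same way. Since $y$ cannot pass all of $B$, we do stop. ∎

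**Proposition 4.7.** *Some rooted state is stable for all sufficiently small $\varepsilon$.*

*Proof.* There are finitely many rooted states with reduced tops and bottoms, since the number of blocks is bounded and every level is a nearby vertex. Each has finitely many values of $(\chi,w)$ on reduced cuts. So stability changes only at finitely many rational *critical* values of $\varepsilon$.

In a rooted state, the top and bottom of the layer $C_x$, $x\in X$, have the same $\chi$ and the same $w$. This is because each disk is the top of one block and the bottom of another.

The state of §1 is rooted. Its top and bottom cross each edge as few times as the positions of the cusps allow, and a normal surface is determined by these crossing numbers. So this state is stable for large $\varepsilon$.

Now suppose a rooted state is stable at a critical value. It remains stable just below that value unless some tight cut is heavier than the top.

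Suppose there is such a cut with the cusp below it, and take a heaviest one. Give the part of $C_x$ above this cut a new level, just above $x$. The resulting state is stable, and (L) is preserved. Apply Proposition 4.6 until the state is rooted again. Call the whole operation a *rise*.

A sequence of rises cannot return to its starting state. If it did, we could repeat it forever. Choose $c\in\mathbb R$ which is crossed by the moving level, in some tetrahedron $\Delta$, and which avoids the orbits of all the stopping points $t_i$. Merging and splitting do not change the union of the blocks above $c$, and the shifts only enlarge it. We would get an increasing sequence of regions in $\Delta$, bounded by normal disks, which gains a core block in every repetition. But disjoint normal disks leave at most six core blocks.

So every sequence of rises is finite. Reversing the order, so is every sequence of *falls*, which deal with heavier tight cuts having the cusp above them. Perform falls until (L) holds, and then perform rises, which preserve (L). In the final state no tight cut is heavier than the top, so it is stable just below the critical value. Continue through all the critical values. ∎

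## §5 Persistence

Take the state given by Proposition 4.7. Its top and bottom maximize $\chi$ among all cuts. Replace each point of $X$ by an interval, and realize the labelling by an equivariant map $\widetilde M\to\mathbb R$ whose level sets, outside these intervals, are normal surfaces.

The preimage of the complement of the open intervals descends to a compact lamination $\Lambda\subset M$. It is transversely oriented by the levels. Its complementary regions are the components of $C_x/P$. Each is a product, with one side in the top and one in the bottom, outside a compact set.

To show that $\Lambda$ is essential [GO], we check four things.

(1) *No leaf is a sphere or a torus.* Normal spheres do not exist. A normal torus is a vertex link, and if one were a leaf, the region containing $\partial M$ would be a collar. Deleting its boundary from the top or bottom would give a cheaper cut.

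(2) *The complementary regions are irreducible.* We noted this before Lemma 4.1.

(3) *Their boundaries are incompressible.* A compression would give a cut with greater Euler characteristic.

(4) *Their boundaries are end-incompressible.* Far out, the two sides of an end-compressing disk would lie in the top and the bottom respectively. They could not lie in one boundary component.

So the leaves, and hence the complementary regions, are $\pi_1$-injective. Each region has fundamental group contained in $P$, and the one containing $\partial M$ has group $P$.

Write each non-product region as a compact core together with product pieces over non-compact surfaces. The vertical annuli are incompressible, since otherwise the region would be a product. The core is therefore a solid torus or $T^2\times I$. Each boundary torus of a core, other than $\partial M$, is divided into annuli which belong alternately to the top and the bottom. By (1), there are at least two of them.

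In particular, the core containing $\partial M$ is a collar with an even, positive number of vertical annuli. Let $d$ be their slope, and let $r\ne d$ be any other slope.

Foliate this collar by the product of $I$ with a linear foliation of slope $r$. Spin the leaves along the horizontal annuli, as the transverse orientation dictates. Treat any other $T^2\times I$ in the same way, using a slope transverse to all its annuli. Foliate each solid torus by spinning its meridian disks.

On the vertical annuli these foliations are transverse to the interval fibers. They extend over the product pieces, because any holonomy on the boundary circles of a non-compact surface extends over the surface. This is Gabai's filling construction [Ga]; see also [DR].

We obtain a co-oriented foliation containing $\Lambda$, with linear boundary of slope $r$. The new leaves in the non-product regions are non-compact, and by (1) there are no torus leaves. So the foliation is taut. For rational $r$ it caps off to a taut foliation of the surgered manifold, in which $\Lambda$ is therefore essential.

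Since $S^3$ has no taut foliation, $d$ must be the meridian. This proves the Theorem, and the Corollary follows from [GO]. ∎

## §6 Some examples

**Small knots.** Suppose the exterior of $K$ contains no closed essential surface. Then every incompressible Seifert surface is free. If $K$ is also non-fibered, it is not a torus knot, so it is hyperbolic. Thus *every non-fibered small knot is persistently laminar and persistently foliar.*

**Seifert's algorithm.** Surfaces produced by Seifert's algorithm are free. The Theorem therefore covers every non-fibered hyperbolic knot whose genus is realized by that algorithm on some diagram. This includes the alternating, positive and homogeneous ones [Cr].

**Alternating knots.** Brittenham [Br] asks whether every non-torus alternating knot has a persistent lamination. Prime non-torus alternating knots are hyperbolic [Me], so the Theorem answers this for all the non-fibered prime ones. Delman and Roberts have announced a proof, by other methods, that non-torus alternating knots are persistently foliar; see [DR].

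## §7 Concluding remarks

We expect the Theorem to hold for all non-fibered hyperbolic knots, but we have not proved this. The main obstacle is Lemma 4.5. If the complement of $F$ contains a closed essential surface, then a point stabilizer in Proposition 3.1 may contain a closed surface group. Its actions on the line can no longer be deformed one generator at a time.

Sections 4 and 5 use only the conclusion of Proposition 3.1. They give a persistent lamination for any hyperbolic knot, fibered or not, whose group has such an action. Whether every hyperbolic knot without L-space surgeries has one seems a natural next question.
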